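\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}{\par\noindent{\sc Proof.-}}{\hspace*{\fill}$\Box$\par\medskip}

\def\Q{\mathbf Q}\def\F{\mathbf F}\def\PP{\mathbf P}\def\AA{\mathbf A}
\def\O{\mathcal O}\def\C{\mathcal C}\def\D{\mathcal D}\def\LL{\mathcal L}
\def\Spec{\operatorname{Spec}}

\title{Forms of arbitrary degree over function fields of $p$-adic curves.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

By a $p$-adic field we mean a finite extension of $\Q_p$. Zeros of forms are always understood to be non-trivial.

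A field is $C_i(d)$ if every form of degree $d$ over it in more than $d^i$ variables has a zero, and $C_i$ if this holds for all $d$. The field $\F_q((\pi))$ is $C_2$, and function fields in one variable over it are $C_3$ (\cite{La}, \cite{Na}). Ax and Kochen \cite{AK} proved that $\Q_p$ is $C_2(d)$ once $p$ is large with respect to $d$. Their theorem does not pass to $\Q_p(t)$. Indeed, Tsen's method converts a form over $\Q_p[t]$ into a system over $\Q_p$ whose size grows with the degree of the coefficients in $t$, so that the exceptional primes depend on the form.

\begin{question}\label{question}
Is there an exponent $i$ such that, for every $d$, the field $\Q_p(t)$ is $C_i(d)$ for all but finitely many $p$? Can one take $i=3$?
\end{question}

For $d=2$ the exponent 3 is correct, by the work of Parimala and Suresh \cite{PS} and of Leep \cite{Le}, the latter based on \cite{HB}. Diagonal forms of higher degree are studied in \cite{Pu}. For arbitrary forms we know of no earlier bound which is polynomial in $d$.

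In this paper \textbf{we answer the first part of Question \ref{question} affirmatively, with $i=4$ and with no hypothesis on the singularities of the forms.} We do not reach the expected exponent 3; see Remark \ref{loss}.

Call a function field in one variable over a $p$-adic field \textbf{tame} if it has a regular projective model whose special fiber has strict normal crossings and multiplicities prime to $p$. Rational function fields are tame. So are the function fields of curves of any genus with good reduction or, if $p>2$, with semistable reduction.

\begin{theorem}\label{main}
For all integers $d,e\ge1$ there exists $p_0(d,e)$ with the following property. Let $p>p_0(d,e)$ and let $K$ be a tame function field in one variable over a $p$-adic field. Then any $e$ forms of degree $d$ over $K$ in more than $ed^4$ variables have a common zero.
\end{theorem}

Writing the unknowns and the equations in a basis of a finite extension, we obtain the first statement below. The second follows from \L o\'s's theorem.

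\begin{corollary}
If $p>p_0(d,n)$, every extension of degree $n$ of a tame function field is $C_4(d)$. Every non-principal ultraproduct of the fields $\Q_p(t)$ is $C_4$.
\end{corollary}

The proof has two independent parts. The first (Theorem \ref{transfer}) carries rational points of smooth rationally connected varieties from characteristic $p$ to $K$. It gives no bound on the degrees of these points, so singular forms cannot be reached from it by passing to a limit. The second (Theorem \ref{core}) replaces an arbitrary system of forms by a smooth rationally connected variety, of complexity bounded independently of $p$, which still has all the points predicted by the Tsen--Lang theorem in characteristic $p$.

\subsection{Models and coherent families.}

Let $F$ be a complete discretely valued field with valuation ring $\O$, uniformizer $\varpi$ and residue field $\kappa$. Let $K$ be the function field of a smooth connected projective curve $C$ over $F$. A \textbf{model} is a regular flat projective $\O$-scheme $\C$ with generic fiber $C$, whose reduced special fiber $\C_0$ has strict normal crossings.

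For $\xi\in\C_0$, let $K_\xi$ be the fraction field of the completed local ring $\hat\O_{\C,\xi}$. A \textbf{branch} is a pair $(P,\eta)$, where $\eta$ is a generic point of $\C_0$ and $P$ is a closed point in its closure. The completion $K_{P,\eta}$ of $K_P$ along $\eta$ contains both $K_P$ and $K_\eta$.

Two rational points of a projective variety are \textbf{R-equivalent} if they are linked by a chain of maps from $\PP^1$, the maps and the linking points being defined over the ground field. Rational connectedness is always meant geometrically.

\begin{definition}
Let $Z$ be a projective $K$-variety and $W\subset\C_0$ an open set. A \textbf{coherent family} on $W$ is a collection of points $z_\xi\in Z(K_\xi)$, $\xi\in W$, such that $z_P$ and $z_\eta$ are R-equivalent over $K_{P,\eta}$ for each branch in $W$.

Suppose that $Z=Z_0\otimes_FK$ and that $a\in C(F)$ specializes to $P\in W$. The \textbf{value} of the family at $a$ is the point of $Z_0(F)$ obtained by specializing $z_P$ along $a$.
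\end{definition}

Here is the plan of the paper. In \S\ref{patching} we show that a coherent family on a rationally connected variety gives rise to a rational point. In \S\ref{discs} we deduce that all the values of a coherent family on a disc are R-equivalent. In \S\ref{passing} we use both results to change the characteristic. The reduction to rationally connected varieties occupies \S\ref{replacing}, and Theorem \ref{main} is proved in \S\ref{conclusion}. The standard results we use, labelled (A1)--(A7), are stated in the Appendix.

Several of our ideas have antecedents. The fields $K_\xi$ come from the patching method of Harbater, Hartmann and Krashen \cite{HHK}. R-equivalence was used to glue sections by Roth and Starr \cite{RS}, and rational curves are used for analytic gluing over $\mathbf C$ in \cite{Go} and \cite{DGX}. Comparing characteristics by means of toroidal morphisms is Denef's approach to the Ax--Kochen theorem \cite{Den}; see also \cite{DK}. Hogadi and Xu \cite{HX} found rationally connected subvarieties in degenerate Fano hypersurfaces, without control of their rational points. The chords of \S\ref{replacing} are a variant of the triangles of Graber, Harris, Mazur and Starr \cite{GHMS}.

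\section{Patching rational points along rational curves.}\label{patching}

In this section and the next, $F$ has characteristic zero.

\begin{proposition}\label{patch}
Let $Z$ be a smooth projective rationally connected $K$-variety which has a coherent family on $\C_0$. Then there exists $z\in Z(K)$. If $Z=Z_0\otimes_FK$ and finitely many points $a\in C(F)$ are given, we may require each $z(a)$ to be R-equivalent to the value of the family at $a$.
\end{proposition}

\begin{proof}
Extend $Z$ to a projective scheme $\mathcal Z\to C$, smooth over $F$; in the second case take $Z_0\times C$. Every local analytic section lies in the smooth locus of $\mathcal Z\to C$.

\medskip\noindent\textit{Step 1: two analytic sections.} By (A2), we may replace each $z_\eta$ by an R-equivalent point defined over the henselization $K_\eta^h$. It then defines a section over a neighborhood of $\eta$ in the Berkovich curve $C^{an}$. This neighborhood contains the residue classes of all but finitely many closed points of the component.

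Choose a finite morphism $f:\C\to\PP^1_\O$ which vanishes at these exceptional points, at the crossings of $\C_0$ and at the specializations of the points $a$ (\cite{HHK}, Proposition 3.3). The $z_P$ with $f(P)=0$ define a section $y_0$ over $\{|f|<1\}$. For $r<1$ close to 1, the $z_\eta$ define a section $y_1$ over $\{|f|\ge r\}$.

\medskip\noindent\textit{Step 2: curves joining them.} Let $\mathcal R$ be the ring of Laurent series in $f$ which converge and are bounded on some annulus $r\le|f|<1$. It is a henselian discretely valued field with residue field $\kappa((f))$ (\cite{Ke}, \S15.1). Since $f$ is finite, $K\otimes_{F(f)}\mathcal R$ is a product of henselian fields, indexed by the branches with $f(P)=0$. The factor indexed by $(P,\eta)$ contains $K_P$ and $K^h_\eta$, and its completion is $K_{P,\eta}$.

Over this factor, consider the smooth scheme of very free maps $\gamma:\PP^1\to Z$ with $\gamma(0)=z_P$ and $\gamma(\infty)=z_\eta$. By (A2) it has a point over the completion, hence over the factor itself. We thus obtain a family $\gamma$ of very free curves joining $y_0$ to $y_1$ over
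$$
N=\{r_0\le|f|\le r_1\},
$$
for suitable $r_0<r_1<1$ in $\sqrt{|F^*|}$, as close to 1 as we wish. Put
$$
V_0=\{|f|\le r_0\},\qquad V_1=\{|f|\ge r_1\},\qquad S_i=V_i\cap N.
$$
These sets are affinoid, and so are $V_0\cup N$ and $V_1\cup N$. We may assume that the points $a$ lie in $V_0$.

\medskip\noindent\textit{Step 3: gluing.} Let $T_i=y_i^*T_{\mathcal Z/C}$, a vector bundle on $V_i\cup N$. Using (A4), identify a neighborhood of $y_i$ with a neighborhood of the zero section of $T_i$. Evaluation at $0$ and $\infty$ is smooth along $\gamma$. Hence $\gamma$ extends to a family $\gamma(v;\lambda)$, $\lambda\in\PP^1$, depending analytically on small $v=(v_0,v_1)\in T_0\oplus T_1$, with end points $v_0$ and $v_1$. Near $\lambda=0$ and $\lambda=\infty$, respectively, we have
$$
\gamma(v;\lambda)=v_0+\lambda G_0(v,\lambda),\qquad
\gamma(v;\lambda)=v_1+\lambda^{-1}G_1(v,\lambda^{-1}),
$$
where $G_0$ and $G_1$ are convergent power series over $N$.

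Choose positive integers $b,c$ with $r_0^b<|\varpi|^c<r_1^b$, and put $\lambda_n=(f^b/\varpi^c)^n$. We look for small $w_i\in T_i(V_i)$ and $v_i\in T_i(N)$ such that
\begin{equation}\label{glue}
w_0-v_0=\lambda_nG_0(v,\lambda_n)\ \text{ on }S_0,\qquad
w_1-v_1=\lambda_n^{-1}G_1(v,\lambda_n^{-1})\ \text{ on }S_1.
\end{equation}
Write this as $\Lambda x=E_n(x)$, where $x=(w,v)$. The linear map $\Lambda$ does not depend on $n$, and it is surjective by Tate's acyclicity theorem on $V_0\cup N$ and on $V_1\cup N$. By the open mapping theorem there is a constant $\mu$ such that every $y$ has a preimage of norm at most $\mu\|y\|$.

On a fixed small ball, the supremum and the Lipschitz constant of $E_n$ tend to 0, because $\lambda_n\to0$ on $S_0$ and $\lambda_n^{-1}\to0$ on $S_1$. Put $x_0=0$ and choose successively such preimages with
$$
\Lambda x_1=E_n(0),\qquad\Lambda(x_{j+1}-x_j)=E_n(x_j)-E_n(x_{j-1}).
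$$
For large $n$ the $x_j$ converge to a solution of (\ref{glue}), and this solution tends to 0 as $n\to\infty$.

The sections $w_0$, $\gamma(v;\lambda_n)$ and $w_1$ now glue to a section over $C^{an}$, which is algebraic by GAGA. On $V_0$ it is arbitrarily close to $y_0$. The last assertion follows, since R-equivalence classes are open.
\end{proof}

\section{R-equivalence on a disc.}\label{discs}

\begin{definition}
Let $Z_0$ be a smooth projective rationally connected $F$-variety. An integer $m$ \textbf{splits} $Z_0$ if the following two conditions hold:

(1) $Z_0$ has a point in a Galois extension of $F$ of degree dividing $m$;

(2) for every field $\Omega\supset F$, any two points of $Z_0(\Omega)$ become R-equivalent in a Galois extension of $\Omega$ of degree dividing $m$.
\end{definition}

Let $u$ be the coordinate on $\PP^1_\O$ and $\bar\infty$ the point at infinity of the special fiber. Let $\D$ be obtained from $\PP^1_\O$ by blowing up closed points which do not lie over $\bar\infty$.

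\begin{proposition}\label{disc}
Assume that $\kappa$ is infinite and that $Z_0$ is split by an integer $m$ invertible in $\kappa$. Then the values at $u=0$ and $u=1$ of any coherent family on $\D_0\setminus\{\bar\infty\}$ are R-equivalent over $F$.
\end{proposition}

\begin{proof}
Let $(\bar\infty,\eta)$ be the branch at infinity and $\Omega$ its field. It has uniformizer $\varpi$ and residue field $\kappa((1/u))$. By (1) and (2), $z_\eta$ becomes R-equivalent to a constant point $\sigma$ after two Galois extensions of degrees dividing $m$, the first one coming from $F$. Apply Abhyankar's lemma to the second extension, and then to its residue extension. We find a finite tamely ramified Galois extension $F'/F$ such that $\sigma\in Z_0(F')$ and
\begin{equation}\label{split}
z_\eta\text{ is R-equivalent to }\sigma\text{ over the field }\Omega(u^{1/m})\otimes_FF'.
\end{equation}

Choose $\alpha\in F'^*$ such that $|\tau\alpha-\alpha|=|\alpha|$ for all $\tau\ne1$ in the Galois group. A uniformizer of $F'$ times a general unit has this property. For $\tau$ in the inertia group it follows from tameness, and every other $\tau$ excludes only a proper $\kappa$-subspace of the residue field of $F'$. Let $G$ be the minimal polynomial of $\alpha$, of degree $n$, and define $\theta:\PP^1_F\to\PP^1_F$ by
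$$
u=\theta(\lambda)=\left(\frac{G(0)}{G(\lambda)}\right)^m.
$$
Then $\theta(0)=1$ and $\theta(\infty)=0$. Extend $\theta$ to a morphism of models $\tilde\D\to\D$. Our family pulls back to a coherent family away from $\theta^{-1}(\bar\infty)$.

Let $\xi\in\theta^{-1}(\bar\infty)$. For any valuation centered at $\xi$, extended to $F'(\lambda)$, we have $|G(\lambda)|<|G(0)|$. Hence $|\lambda-\tau\alpha|<|\alpha|$ for exactly one $\tau$, and the $\tau\alpha/\lambda$ are units with distinct residues. By normality, the monic polynomial $G(\lambda w)/\lambda^n$ in $w$ has coefficients in the local ring at $\xi$, and $w=1$ is a simple root of its reduction. Hensel's lemma gives an embedding $F'\to F(\lambda)_\xi$. By uniqueness of the lifted root, these embeddings are compatible along branches.

Assign the point $\sigma$ to each such $\xi$. The field of a branch leaving $\theta^{-1}(\bar\infty)$ contains $\Omega$, $F'$ and an $m$-th root of $u$. By (\ref{split}), we now have a coherent family on all of $\tilde\D_0$. Proposition \ref{patch}, applied with the points $\lambda=0,\infty$, completes the proof.
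\end{proof}

\section{Passing from characteristic $p$ to characteristic zero.}\label{passing}

\begin{definition}\label{datum}
A \textbf{toroidal datum} over a noetherian ring $A$ is a morphism $f:Z\to B$ of smooth projective $A$-schemes, together with an open set $U\subset B$, such that:

(1) the complements of $U$ and $f^{-1}(U)$ are relative strict normal crossings divisors, called the boundaries, and $f$ is log smooth for the associated log structures;

(2) $U$ is a principal open subset of $\AA^r_A$, on which some very ample line bundle of $B$ is trivial;

(3) the fibers over the points of $U$ of characteristic zero are rationally connected, and are split by a fixed integer $m$ invertible in $A$.
\end{definition}

Fix such a datum. Let $\O$ be a complete discrete valuation ring over $A$. Consider two $\O$-points of $Z$, or of $B$, which lie generically outside the boundary. We call them \textbf{congruent} if they have the same reduction and, for each local equation $x$ of a boundary component, the ratio of the two values of $x$ lies in $1+\varpi\O$.

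\begin{lemma}\label{congruent}
(1) Two congruent points of $B$ are the values at $u=0,1$ of an $\O\langle u\rangle$-point whose reduction is constant and on which each boundary equation is a constant times an element of $1+\varpi\O\langle u\rangle$.

(2) Assume that $F$ has characteristic zero and $\kappa$ is infinite. Then congruent points $z,z'$ of $Z$ with the same image $b\in B(\O)$ are R-equivalent in the fiber $Z_b$ over $F$.
\end{lemma}

\begin{proof}
Near the reduction of $b$, let $y_j$ be the boundary equations. Define $B'$ by adjoining units $w_j$ subject to $y_j=y_j(b)w_j$. Then $B'$ is smooth over $\O$, and its cotangent bundle is the pull-back of the logarithmic cotangent bundle of $B$. The points congruent to $b$ are the points of $B'(\O)$ with the same reduction as $(b,1)$. The straight segment between two such points, in \'etale coordinates, proves (1).

Define $Z'$ from $z$ in the same way. By log smoothness, $Z'\to B'$ is smooth. The points $z,z'$ lie in its fiber over $(b,1)$ and have the same reduction. They are therefore the values at $0$ and $1$ of an $\O\langle u\rangle$-point of this fiber, and (2) follows from Proposition \ref{disc}.
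\end{proof}

From now on, a model $\C$ is equipped with a strict normal crossings divisor $D\supset\C_0$, and $\C_0$ carries the induced log structure.

\begin{definition}
Two models $\C$, $\C'$, over possibly different valuation rings over $A$, are \textbf{matched} if an isomorphism of log schemes $\C_0\cong\C'_0$ over $A$ is given. Rational maps from $\C$ and $\C'$ to $B$, or to $Z$, \textbf{agree} at $\xi\in\C_0$ if both are log morphisms near $\xi$ and their restrictions to $\C_0$ coincide near $\xi$ as log morphisms.
\end{definition}

\begin{lemma}\label{match}
(1) A tame function field over a $p$-adic field with residue field $k$ has a model matched with a model over $k[[\pi]]$.

(2) Suppose that one of two matched models is blown up at a closed point, or that a horizontal component is added to its divisor. Then the same can be done to the other one, so that the models remain matched and maps which agreed continue to agree.
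\end{lemma}

\begin{proof}
(1) A model with multiplicities prime to $p$ is log smooth over its base. Its special fiber is thus a projective log smooth curve over the standard log point of $k$. Coherent $H^2$ vanishes on a curve, so by (A5) this fiber and an ample line bundle deform over $k[[\pi]]$. The deformation is algebraic by Grothendieck's existence theorem. It has the same charts as the given model, hence is regular with strict normal crossings.

(2) At the closed point $P$ in question, choose regular parameters $x,y$ on $\C$ and $x',y'$ on $\C'$ as follows. Those which define components of $D$ and $D'$ correspond under the isomorphism of log structures. The remaining ones, if any, have the same restriction to $\C_0$.

If $y=0$ is the added component, add $y'=0$ to $D'$. Since the base is henselian, this curve meets the special fiber only at $P$. In the case of a blowing up, identify the exceptional lines over the residue field of $P$ by $x/y=x'/y'$. In both cases the new log structures have charts given by the same monomials in $x,y$ and in $x',y'$. These charts define an isomorphism which is compatible with the old one.
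\end{proof}

\begin{lemma}\label{copy}
Let $\C$, $\C'$ be matched, with $\C$ generically of characteristic zero. Suppose that maps $\phi,\phi'$ to $B$ agree at $\xi$, and let $z'$ be a lift of $\phi'$ to $Z$ which is a morphism near $\xi$. Then $\phi$ has a lift $z_\xi\in Z(\hat\O_{\C,\xi})$ whose logarithmic restriction to $\C_0$ is that of $z'$. We call it a \textbf{copy} of $z'$ at $\xi$.

Copies of $z'$ at the two points of a branch are R-equivalent in $Z_\phi(K_{P,\eta})$.
\end{lemma}

\begin{proof}
The boundary of $Z$ is the preimage of that of $B$, so $z'$ is a log morphism. Restrict it to $\C_0$, and lift it over $\phi$ through the infinitesimal neighborhoods of $\C_0$ in $\Spec\hat\O_{\C,\xi}$, using (A5). The two copies along a branch are congruent over the valuation ring of $K_{P,\eta}$, so Lemma \ref{congruent} (2) applies.
\end{proof}

\begin{lemma}\label{approx}
(1) Let $R$ be an $A$-algebra and $g$ a non-zero-divisor in its Jacobson radical. Let $\psi\in B(R)$ map $\Spec R[1/g]$ into $U$. For large $n$, any point of $\AA^r(R[1/g])$ congruent to $\psi$ modulo $g^nR$ extends to a point of $B(R)$. This point equals $\psi$ modulo $g$, and its boundary equations differ from those of $\psi$ by factors congruent to 1 modulo $g$.

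(2) Let $\C$, $\C'$ be matched, with function fields $K$, $K'$, and let $\phi:\C\to B$ be a log morphism. Given finitely many closed points of $\C_0$, there exists $\phi'\in U(K')$ which agrees with $\phi$ at all of them.
\end{lemma}

\begin{proof}
(1) On $U$, a projective embedding of $B$ is given by regular functions $G_i$ without common zeros. The $G_i(\psi)$ generate an invertible fractional ideal which lies between two powers of $g$. The perturbation changes them by elements of $g^{n-n_0}R$, with $n_0$ independent of $n$. So the new point extends to $R$, and is congruent to $\psi$ modulo a power of $g$ which grows with $n$. The boundary equations of $\psi$ divide a fixed power of $g$, which gives the last assertion.

(2) Let $R$ be the semi-local ring of $\C'$ at the given points, $\hat R$ its completion along the special fiber and $g\in R$ an equation of $D'$. By (A5), the log morphism $\phi|_{\C_0}$ lifts to $\psi\in B(\hat R)$. The horizontal part of $D'$ is finite over the complete base ring, so $R/g^nR=\hat R/g^n\hat R$. We may therefore approximate the affine coordinates of $\psi$ by elements of $R[1/g]$. Now apply (1) to $\hat R$, which is faithfully flat over $R$.
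\end{proof}

\begin{theorem}\label{transfer}
Let $E$ be a $p$-adic field with residue field $k$, and let $A\to\O_E$ be a homomorphism. Regard $L=k((\pi))$ as an $A$-algebra through $k$. Assume that for every smooth connected projective curve $C'$ over $L$, every point of $U(L(C')(u))$ lifts to $Z$. Then, for every tame function field $K$ over $E$, every point $\phi\in U(K)$ lifts to $Z(K)$.
\end{theorem}

\begin{proof}
By Lemma \ref{match} and embedded resolution on regular surfaces, there is a model $\C$ of $K$ on which $\phi$ is a log morphism, and which is matched with a model $\C'$ over $k[[\pi]]$. Let $K'$ be the function field of $\C'$.

By Lemma \ref{approx} (2), there exists $\phi_0\in U(K')$ which agrees with $\phi$ at a point of each component, hence outside a finite set $\mathcal P\subset\C_0$. Enlarge $\mathcal P$ so that it meets every component, and choose $\phi_1\in U(K')$ which agrees with $\phi$ on $\mathcal P$.

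At each generic point $\eta$ of $\C_0$, the points $\phi_0$ and $\phi_1$ are congruent. Join them by a disc over $\hat\O_{\C',\eta}$ as in Lemma \ref{congruent} (1). Approximate these finitely many discs simultaneously by a polynomial map
$$
\Phi\in K'[u]^r,\qquad\Phi(0)=\phi_0,\quad\Phi(1)=\phi_1.
$$
By Lemma \ref{approx} (1), we may assume that $\Phi$ has, at each $\eta$, the properties listed in Lemma \ref{congruent} (1). By hypothesis, $\Phi$ has a lift $z\in Z(K'(u))$. For $i=0,1$ put $z_i=z(i)\in Z(K')$, and let $z_{i,\eta}$ be a copy of $z_i$ at $\eta$.

\medskip\noindent\textit{Claim.} The points $z_{0,\eta}$ and $z_{1,\eta}$ are R-equivalent in $Z_\phi(K_\eta)$.

\medskip\noindent\textit{Proof of the claim:} Put $\O=\hat\O_{\C,\eta}$ and $\O'=\hat\O_{\C',\eta}$, and choose corresponding uniformizers $\varpi,\varpi'$. This matches $\PP^1_\O$ with $\PP^1_{\O'}$, where the divisors consist of the special fiber and the sections $u=0,1$. The constant map $\phi$ agrees with $\Phi$ away from $\bar\infty$.

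Blow up both models until $z$ is a morphism away from $\bar\infty$. By Lemma \ref{copy}, copies of $z$ form a coherent family there. At the point where the section $u=i$ meets the special fiber, a boundary equation of $Z$ pulls back to $w\varpi^n$ under the copy and to $w'\varpi'^n$ under $z$. Here $w$ and $w'$ are units with the same residue. Thus the value of the family at $u=i$ is congruent to $z_{i,\eta}$. The residue field of $\O$ is infinite, so the claim follows from Proposition \ref{disc} and Lemma \ref{congruent} (2).
\medskip

Finally, blow up $\C$ and $\C'$ until $z_0$ and $z_1$ are morphisms. At each point of the new special fiber lying over $\mathcal P$, take a copy of $z_1$. At every other point, take a copy of $z_0$. If both kinds occur on a branch, its generic point is one of the original $\eta$. By Lemma \ref{copy} and the claim, the family is coherent, and Proposition \ref{patch} gives the required point.
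\end{proof}

\section{Replacing a system of forms by a rationally connected variety.}\label{replacing}

Let $k$ be an ultraproduct of finite fields $k_\nu$, and assume that $k$ has characteristic zero. The words ``almost all $\nu$'' refer to the ultrafilter. An object of finite presentation over $k$ determines an object over $k_\nu$ for almost all $\nu$, and any given constructible property is preserved. We use the same letter for both. Write $L=k_\nu((\pi))$ and $B=\PP^r$, where $r\ge1$.

\begin{theorem}\label{core}
Let $X\subset\PP^{N-1}_k\times B$ be defined by $e$ forms of bidegree $(d,a)$, with $N>ed^4$. There exist a smooth projective $k$-variety $Y$ and a morphism $Y\to X$ such that:

(1) $Y\to B$ is surjective, with rationally connected generic fiber;

(2) for almost all $\nu$, and for every smooth connected projective curve $C'$ over $L$, every point of $B(L(C')(u))$ lifts to $Y$.
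\end{theorem}

We will take $Y$ minimal with respect to a quantitative version of (2). If it were not rationally connected, attaching chords to a curve would force the lift of that curve into a hypersurface of bounded degree, contradicting minimality.

\begin{definition}
A \textbf{test curve} consists of a geometrically connected projective nodal curve $\Gamma$ over $L$ with a smooth rational point, an ample line bundle $\LL$, and elements
$$
f_0,\dots,f_r\in H^0(\Gamma,\LL)[u].
$$
We require that the $f_i$ do not all vanish at any node or on any component, and that $\phi=(f_0:\dots:f_r)$ be non-constant on some component of $\Gamma_{L(u)}$. The \textbf{size} of $\Gamma$ is $|\Gamma|=p_a(\Gamma)+\deg\LL$. Its \textbf{height} is $\max\deg_uf_i$.
\end{definition}

A \textbf{family} is a projective morphism $Y\to B\times S$, where $S$ is quasi-projective over $k$, together with a line bundle $H$ on $Y$ which is very ample over $S$. A \textbf{lift} of a smooth test curve is a morphism $z:\Gamma_{L(u)}\to Y_s$ over $\phi$, for some $s$ in the \emph{finite} set $S(k_\nu)$. Its degree is $\deg z^*H$. Its height is the least $b$ such that $z$ has homogeneous coordinates in $L(\Gamma)[u]$ of degree at most $b$ in $u$.

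\begin{definition}
A family is \textbf{good} if there is an integer $c\ge1$ and, for almost all $\nu$, a function $\beta_\nu$ with the following property. Every smooth test curve $\Gamma$ of height at most $\delta$ has a lift of degree at most $c|\Gamma|$ and height at most $\beta_\nu(\delta)$.
\end{definition}

It is essential that $c$ does not depend on $\nu$. The notion does not depend on $H$.

\begin{lemma}\label{tsen}
The family $X$, with $S=\Spec k$, is good.
\end{lemma}

\begin{proof}
Let $P\in\Gamma(L)$. We seek $N$ coordinates in $H^0(\Gamma,\O(c|\Gamma|P))[u]$, of degree at most $c(\delta+1)$ in $u$. There are at least $Nc(c-1)|\Gamma|(\delta+1)$ unknown coefficients. They must satisfy at most $e(dc+a+1)^2|\Gamma|(\delta+1)$ homogeneous equations of degree $d$. For $c$ large in terms of $N,e,d,a$, the first number exceeds $d^2$ times the second, and (A7) applies.
\end{proof}

\subsection{Limits and unions.}

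\begin{lemma}\label{limit}
Let $\Gamma$ be a test curve of height at most $\delta$. There are smooth test curves $\Gamma_j$, $j\in\mathbf N$, of size at most $3|\Gamma|$ and height at most $\delta$, with the following property.

Suppose that infinitely many $\Gamma_j$ have lifts $z_j$ to the same $Y_s$, of degree at most $n$ and height at most $b$. Then each irreducible component of $\Gamma$ has a lift to $Y_s$ of height at most $b$. At each geometric node, the two values are equal or are joined by a chain of rational curves in a fiber of $Y_s\to B$. The total degree of these lifts and chains is at most $n$.

Suppose, moreover, that $V$ is a finite-dimensional space of sections of a line bundle on $Y_s$, and that $h_j(z_j)=0$, where the $h_j\in V\otimes_{k_\nu}L[u]$ have bounded degree and converge to $h$. Then $h$ vanishes on the lifts of all the components.

If $\Gamma$ is smooth, one may take $\Gamma_j=\Gamma$.
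\end{lemma}

\begin{proof}
By duality, $\omega_\Gamma\otimes\LL^2$ has a section $\tau$ which vanishes at no node and on no component, and $H^1(\omega_\Gamma\otimes\LL^3)=0$. Pointed nodal curves with a line bundle are unobstructed and smoothable. So $(\Gamma,\omega_\Gamma\otimes\LL^3)$ and its rational point deform to a family $\mathcal G\to T$ with smooth general fiber, over a smooth pointed $L$-curve $(T,0)$. The coefficients of the $\tau f_i$ extend to $\mathcal G$ near $0$. Let $\Gamma_j$ be the fibers over points of $T(L)\setminus\{0\}$ which tend to 0. If $\Gamma$ is smooth, we may use the constant family instead.

Let $L^\#$ be a non-principal ultrapower of $L$ over the given indices $j$. Since $L$ is locally compact, the bounded elements of $L^\#$ form a valuation ring with residue field $L$. Its Gauss extension to $L^\#(u)$ has residue field $L(u)$. As degrees and heights are bounded, the $z_j$ define a lift over $L^\#(u)$.

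Specialize this lift at the generic points of $\Gamma$. We obtain lifts of the components, defined over $L(u)$, of height at most $b$ and annihilated by $h$.

To describe the nodes, specialize the graph in the relative Hilbert scheme. This specialization can be realized over a discrete valuation ring, after extending the residue field. Over that ring, $\mathcal G$ gives a surface with singularities of type $A$ at worst. Resolve these singularities and the indeterminacy of the lift. The exceptional curves form trees of rational curves. Those over the nodes are contracted in $B$, because the $\tau f_i$ do not all vanish there. The bound follows from the constancy of the total degree.
\end{proof}

Since $S(k_\nu)$ is finite, any sequence of lifts has a subsequence with constant $s$. Likewise, any sequence of non-zero $h_j$ of bounded degree has, after scaling, a subsequence with non-zero limit.

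We will apply Lemma \ref{limit} to the following construction. Let $\Gamma_i$ be finitely many smooth test curves, defined over finite separable extensions $L_i$ of $L$. Glue a general $L_i$-point of each $\Gamma_i$ to a closed point of $\PP^1_L$ with residue field $L_i$, using distinct closed points. Give $\PP^1$ the line bundle of degree $\sum[L_i:L]$, and extend the sections by interpolation. We call the resulting test curve the \textbf{join}. Its height is the largest of the given heights, and its size is at most $2\sum[L_i:L]\,|\Gamma_i|$.

\begin{lemma}\label{union}
If the disjoint union of families $Y_1,\dots,Y_l$, over the disjoint union of their bases, is good, then some $Y_i$ is good.
\end{lemma}

\begin{proof}
Let $c,\beta_\nu$ be bounds for the union, and suppose that no $Y_i$ is good. For almost all $\nu$ there is then a $\delta$, and there are smooth test curves $\Gamma_i$ of height at most $\delta$, such that $\Gamma_i$ has no lift to $Y_i$ of degree at most $6lc|\Gamma_i|$ and height at most $\beta_\nu(\delta)$.

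Let $n$ be a common multiple of the $|\Gamma_i|$, and join $n/|\Gamma_i|$ copies of each $\Gamma_i$. The join has size at most $2ln$. By Lemma \ref{limit}, all its components lift to a single $Y_i$, with total degree at most $6lnc$. Some copy of $\Gamma_i$ then has a lift of degree at most $6lc|\Gamma_i|$, a contradiction.
\end{proof}

The next lemma moves the coefficients of an equation into $k_\nu$. It rests on the fact that $L$ is isomorphic to its totally ramified extensions.

\begin{lemma}\label{constants}
Fix $\nu$. For each $s\in S(k_\nu)$, let $V_s$ be a finite-dimensional space of sections of a line bundle on $Y_s$. Suppose that every smooth test curve $\Gamma$ of height at most $\delta$ has a lift of degree at most $c|\Gamma|$ and height at most $\beta(\delta)$, which is annihilated by a non-zero element of $V_s\otimes L[u]$ of degree at most $\beta(\delta)$.

Then every such $\Gamma$ has a lift of degree at most $6c|\Gamma|$ and height at most $\beta(\delta)$, which is annihilated by a non-zero element of $V_s$.
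\end{lemma}

\begin{proof}
Let $J$ be prime to the characteristic. Transport $\Gamma$ to $L_J=k_\nu((\pi^{1/J}))$ by $\pi\mapsto\pi^{1/J}$, and form the join of this single curve, of size at most $2J|\Gamma|$. Apply Lemma \ref{limit}. The lifts of the $J$ conjugate components have the same degree, so each has degree at most $6c|\Gamma|$. They are annihilated by a non-zero element of $V_s\otimes L[u]$.

Transporting back, we get a lift of $\Gamma$ annihilated by some $h_J$ with coefficients in $k_\nu[[\pi^J]]$, not all divisible by $\pi$. Let $J\to\infty$ and apply Lemma \ref{limit} again. We obtain a lift with the same bounds, annihilated by a non-zero element of $V_s[u]$ of degree at most $\beta(\delta)$.

Now apply this result to the test curves $f_i(u/\pi^j)$, $j\in\mathbf N$, and call the lifts $z_j$. Infinitely many of them have the same $s$ and the same equation $h\in V_s[u]$. Dividing by a power of $u$, we may assume that $h(0)\ne0$. Then $z_j(\pi^ju)$ is a lift of $\Gamma$, annihilated by $h(\pi^ju)$, and $h(\pi^ju)\to h(0)$. A last application of Lemma \ref{limit} finishes the proof.
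\end{proof}

\subsection{Minimal good families.}

Consider the good families which admit a $B$-morphism to $X$. They exist by Lemma \ref{tsen}. Choose one for which the pair
$$
\left(\max_s\dim Y_s,\ \dim S\right)
$$
is lexicographically minimal. By Lemma \ref{union}, we may assume that $Y$ and $S$ are integral and that $Y$ dominates $S$.

By the same lemma and minimality, goodness is preserved when we shrink $S$. It is also preserved when we replace $Y$ by a projective birational modification. Indeed, a lift either lies in a fixed proper closed subset of $Y$, or passes to the modification with its degree and height multiplied by at most a constant.

So we may assume that $Y$ is smooth over $S$. Since $k_\nu$ is algebraically closed in $L(\Gamma)(u)$, we may also replace $S$ by the Stein factorization. The fibers $Y_s$ are then geometrically integral.

The generic fiber of $Y\to B\times S$ is non-empty and geometrically integral. Otherwise, after shrinking $S$, every $Y_s\to B$ would factor through a proper closed subset, or through a geometrically integral, generically \'etale cover of degree greater than 1. By Bertini's theorem, a line over $L$ which is generic over $k_\nu$ would then have no lift.

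Let $\psi:Y\to Q$ be the maximal rationally connected quotient over $B\times S$. Modifying and shrinking once more, we may assume that $\psi$ is a morphism, that $Q$ is projective over $B\times S$ and that $Q$ is smooth over $S$.

\begin{proposition}\label{chords}
We have $\dim Q_s=r$. In other words, the general fiber of $Y_s\to B$ is rationally connected for every $s$.
\end{proposition}

\begin{proof}
Suppose that $n=\dim Q_s>r$. Choose $H_Q$ very ample on $Q$ over $S$, and choose $H$ so that $H-\psi^*H_Q$ is ample over $S$. Degrees on $Q$ are taken with respect to $H_Q$. Let $c,\beta_\nu$ be bounds for $Y$, and put $c_1=72cn$.

Let $Q'\subset Q$ be the closed set swept out by the rational curves of degree at most $c_1$ in the fibers of $Q\to B\times S$. By (A1), the smooth fibers are not uniruled, so $Q'_s\ne Q_s$ for all $s$.

\medskip\noindent\textit{Step 1: hypersurfaces of bounded degree.} A \textit{short line} is a curve in $Q_s$, of degree at most $36c$, which maps isomorphically onto a line of $B$. Let $y\in Q_s\setminus Q'$. By (A3), only finitely many short lines through $y$ lie over a given line of $B$. Hence the union $\Sigma_y$ of the short lines through $y$ has dimension at most $r$. For $y\in Q'_s$, put $\Sigma_y=Q'_s$.

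The $\Sigma_y$ form a constructible family of non-dense subsets of the $Q_s$. By noetherian induction on $Q$ there is an integer $D$, with $V_s=H^0(Q_s,H_Q^D)$ forming a vector bundle $V$ on $S$, and there is a map
$$
y\longmapsto[h_y]\in\PP(V_s),\qquad h_y|_{\Sigma_y}=0,
$$
which is a morphism on each stratum of a finite stratification of $Q$. These statements remain true over $k_\nu$ for almost all $\nu$. Fix such a $\nu$.

\medskip\noindent\textit{Step 2: attaching chords.} Let $\Gamma$ be a smooth test curve of height at most $\delta$, defined over a finitely generated field $k_1$ with $k_\nu\subset k_1\subset L$. Put $M=16n|\Gamma|$. Choose $2M$ points $t_j,t'_j\in\Gamma(L)$ which are generic and independent over $k_1$. This is possible because $\Gamma(L)$ contains an analytic disc. For each $j$, glue to $\Gamma$ at $t_j$ and $t'_j$ a projective line with the bundle $\O(1)$, and extend the $f_i$ linearly. This chord maps isomorphically onto the line through $\phi(t_j)$ and $\phi(t'_j)$.

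The new test curve has size $|\Gamma|+2M\le3M$. Lemma \ref{limit} gives lifts and chains in some $Y_s$, of total degree at most $9cM$. Let $z$ be the lift of $\Gamma$, and put $q=\psi\circ z$. For at least $3M/4$ of the indices $j$, the lift of the $j$-th chord and its two chains have total degree at most $36c$.

\medskip\noindent\textit{Step 3: we have $q(\Gamma)\subset\{h_y=0\}$ for some $y=q(t'_j)$.} This is clear if $q(\Gamma)\subset Q'$, so assume the contrary. Let $\Omega$ be an algebraic closure of $k_1(u)$, and let $\mathcal F$ be the closure of the point $[q]$ in the $\Omega$-scheme of sections of $\Gamma\times_BQ_s\to\Gamma$. We claim that
\begin{equation}\label{dimension}
\dim\mathcal F\le M/2.
\end{equation}
Put $b=4|\Gamma|+4$, so that $nb\le M/2$. If (\ref{dimension}) failed, the section $q$ would move while keeping its values at $b$ general points. Apply (A3) with the ample class given by $H_Q$ plus $c_1+1$ times a fiber over $\Gamma$. We get a rational curve through one of these values, of degree at most
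$$
\frac{2(9cM+c_1+1)}b\le c_1.
$$
Such a curve lies in a fiber over $\Gamma$. Thus a general value of $q$ lies in $Q'$, a contradiction. This proves (\ref{dimension}).

The $2M$ points have transcendence degree $2M$ over $\Omega$. By (\ref{dimension}), their transcendence degree over $\Omega([q])$ is at least $3M/2$. So at most $M/2$ of the pairs $(t_j,t'_j)$ fail to be generic in $\Gamma\times\Gamma$ over $\Omega([q])$.

Choose a generic pair whose chord and chains have degree at most $36c$. Then $q(t_j)$ and $y=q(t'_j)$ lie outside $Q'$, so $\psi$ contracts both chains. The image of the chord is therefore a short line through $y$ and $q(t_j)$. Hence $h_y(q(t_j))=0$. Since $t_j$ is generic over $\Omega([q],t'_j)$, the section $h_y$ vanishes on $q(\Gamma)$.

\medskip\noindent\textit{Step 4: the contradiction.} The lift $z$ has degree at most $144cn|\Gamma|$. Both $z$ and the $L(u)$-point $z(t'_j)$ have height at most $\beta_\nu(\delta)$. So $h_y$ can be taken in $V_s\otimes L[u]$, of degree bounded in terms of $\nu$ and $\delta$. By Lemma \ref{constants}, the family of hypersurfaces
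$$
\{h\circ\psi=0\}\subset Y_s,\qquad(s,[h])\in\PP(V),
$$
is good. It maps to $X$ and its fibers have smaller dimension than those of $Y$. This contradicts minimality.
\end{proof}

\begin{proof}\textit{(of Theorem \ref{core})}
Let $Y$ be the family just constructed, and fix a $\nu$ for which the condition of goodness holds. Take finitely many curves $C'$, each with a point of $B(L(C')(u))$. Together with one smooth test curve, they can be glued to a projective line at separable closed points, as in the construction of the join. By Lemma \ref{limit}, they all lift to a common $Y_s$.

Since $S(k_\nu)$ is finite, some $s_\nu\in S(k_\nu)$ serves for all curves and all points at once. The $s_\nu$ define a point $s\in S(k)$. The fiber $Y_s$ satisfies (2), and it satisfies (1) by Proposition \ref{chords}.
\end{proof}

\section{The Main Theorem: zeros of forms over $p$-adic function fields.}\label{conclusion}

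\begin{proof}\textit{(of Theorem \ref{main})}
It is enough to treat $N=ed^4+1$ variables. Suppose that the theorem fails. Then there are primes $p_\nu\to\infty$, tame function fields $K_\nu$ over $p_\nu$-adic fields $E_\nu$, and systems over $K_\nu$ without zeros. Let $k_\nu$ be the residue field of $E_\nu$. Let $K^*$, $\O^*$ and $k$ be the ultraproducts of the $K_\nu$, the $\O_{E_\nu}$ and the $k_\nu$ for a non-principal ultrafilter. The local ring $\O^*$ is henselian and its residue field $k$ has characteristic zero, so we may lift $k$ to a subfield of $\O^*$.

Our systems define a system over $K^*$ without zeros. Its coefficients lie in a subfield $K_1$ which is finite, say of degree $n$, over a purely transcendental extension $k(b_1,\dots,b_r)$, with $r\ge1$. Let $X_1$ be its zero locus over $K_1$. Expanding in a basis of $K_1$ gives $ne$ forms of degree $d$ in $nN$ variables over $k(b)$. Clear denominators and apply Theorem \ref{core}, obtaining $Y\to\PP^r$. The generic fiber $Y_b$ is geometrically integral, so $k(Y)\otimes_{k(b)}K_1$ is a field, and the original system has a zero in it. In other words, there is a rational map
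\begin{equation}\label{map}
Y_b\otimes_{k(b)}K_1\dashrightarrow X_1.
\end{equation}

By (A6), $Y\to\PP^r$ has a projective birational model $Z\to B$ satisfying (1) and (2) of Definition \ref{datum}. We may take $U$ so small that $Y$ is smooth over $U$ and that $Z\to Y$ is birational on each fiber over $U$. Spread everything out over a finitely generated subring $A\subset k$.

By (A1), the evaluation map from the scheme of very free curves to $Z_U\times_UZ_U$ is smooth and surjective in characteristic zero, as is $Z_U\to U$. Both maps therefore have sections over \'etale coverings of finite type. If $l$ bounds the degrees of the fibers of these coverings, then $m=l!$ splits every fiber of characteristic zero. After inverting $m$, we have a toroidal datum over $A$.

For almost all $\nu$, the inclusion $A\subset\O^*$ gives a homomorphism $A\to\O_{E_\nu}$, and $b$ gives a point $b_\nu\in U(K_\nu)$. The hypothesis of Theorem \ref{transfer} holds by Theorem \ref{core} (2) and the Lang--Nishimura lemma (A7). Hence $b_\nu$ lifts to $Z(K_\nu)$.

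It follows that the smooth variety $Y_b$ has a $K^*$-point. By (\ref{map}) and the Lang--Nishimura lemma, so does $X_1$. This contradiction completes the proof.
\end{proof}

\begin{remark}\label{loss}
If the variable $u$ is omitted, the proof of Theorem \ref{core} works for $N>ed^3$. This variable is needed only in the proof of Theorem \ref{transfer}, to compare the lifts of $\phi_0$ and $\phi_1$. We use two maps there because $\phi|_{\C_0}$ need not extend to all of $\C'$. Whether $\Q_p(t)$ is $C_3(d)$ for large $p$ is not decided here.
\end{remark}

\appendix
\section{Rational curves and log smooth morphisms.}

We collect here the known results used above. A map $\gamma:\PP^1\to Z$ to a smooth variety is \textbf{very free} if $\gamma^*T_Z$ is ample. Evaluation at two points is smooth at such a map, also in families.

\medskip\noindent\textbf{(A1)} The following hold for smooth projective varieties in characteristic zero (\cite{Ko1}, Chapter IV). Uniruledness and rational connectedness are deformation invariant. On a rationally connected variety, any two geometric points are the images of $0$ and $\infty$ under a very free map. The maximal rationally connected quotient is defined over the ground field, and it is not uniruled \cite{GHS}.

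\medskip\noindent\textbf{(A2)} Let $Z$ be smooth, projective and rationally connected over a complete discretely valued field $F$ of characteristic zero. Any two R-equivalent points of $Z(F)$, distinct or not, are the images of $0$ and $\infty$ under a very free map defined over $F$ (\cite{Ko2}, \cite{Ko3}). Consequently, R-equivalence classes are open. We also use that the points of a smooth variety over a henselian discretely valued field are dense in its points over the completion.

\medskip\noindent\textbf{(A3)} Let $q$ be a non-constant map from a smooth projective curve to a projective variety with an ample class $H$, over an algebraically closed field of any characteristic. Suppose that $q$ moves in a family of positive dimension which fixes the images of $b\ge1$ points. Then one of these images lies on a rational curve of degree at most $2(\deg q^*H)/b$ (Miyaoka--Mori; see \cite{Deb}, Proposition 3.5).

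If the family consists of sections of a projective fibration over the curve, all passing through one point, then the rigidity lemma gives a degeneration containing a vertical rational curve through that point. Its degree is at most that of the sections (\cite{Ko1}, II.5).

\medskip\noindent\textbf{(A4)} Let $y$ be a section of a smooth quasi-projective scheme over an affinoid algebra. An analytic neighborhood of $y$ is isomorphic to a neighborhood of the zero section of its normal bundle. To see this, lift the conormal module to functions on an affine neighborhood of $y$ and apply the inverse function theorem. In the same way, a lift of $y$ along a smooth morphism extends to an analytic section of that morphism near $y$.

\medskip\noindent\textbf{(A5)} A log smooth morphism has the lifting property for strict nilpotent thickenings of affine fine log schemes. The obstructions to deforming an integral log smooth scheme lie in the second cohomology of coherent sheaves. For smooth schemes with normal crossings boundaries, a log morphism is log smooth exactly when it is surjective on logarithmic tangent bundles (\cite{Ka}, \S\S3--4).

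\medskip\noindent\textbf{(A6)} A dominant morphism of projective varieties in characteristic zero becomes, after projective birational modifications, a log smooth morphism of smooth varieties with strict normal crossings boundaries \cite{ADK}. The open part of the base may be replaced by any smaller dense affine open set, by base change followed by toroidal resolution \cite{Ni}. The boundary components of the source which do not lie over the boundary of the base may be omitted, since this only enlarges the logarithmic tangent bundle.

\medskip\noindent\textbf{(A7)} Any $e$ forms of degree $d$ in more than $ed^2$ variables over $\F_q((\pi))$ have a common zero (\cite{La}, \cite{Na}). If a variety with a smooth rational point maps rationally to a proper scheme, then the latter has a rational point (the Lang--Nishimura lemma).

\end{document}
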